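# Zero-Knowledge PCPs against Superposition Queries through Quantum Lazy Sampling

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose that a probabilistically checkable proof (PCP) is stored on a device that can be queried in superposition. Can it convince a verifier that reads a constant number of bits, while revealing nothing to a verifier that makes many quantum queries? Existing zero-knowledge PCPs come with simulators only for classical queries, and perfect classical zero knowledge does not prevent a quantum verifier from extracting the entire witness.

Our main result is a zero-knowledge PCP theorem for quantum verifiers. For every polynomial $q^*$, every language in NP has a polynomial-length PCP that is checked with $O(1)$ non-adaptive bit queries and is perfect zero knowledge against $q^*$ superposition queries. Next, we show that every language in NEXP has an exponential-length, constant-query PCP that is perfect zero knowledge against all efficient quantum verifiers. Both results are unconditional, and the simulator never rewinds the verifier.

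The simulator samples the proof lazily and in superposition. Its main ingredient is an efficient way to turn what a verifier has learned about a random polynomial into a canonical reference polynomial, without recovering the points that were queried.

## 1 Introduction

Suppose that a prover writes down a very long proof, and a verifier may inspect it through a limited number of queries. The proof is *zero knowledge* if whatever the verifier sees can be generated efficiently without the witness [KPT97]. Can this be guaranteed when the queries are made in superposition? Even one such query touches every position of the proof, so the classical strategy of sampling only the requested positions is not available.

In this work, we show that it can, with the parameters of the PCP theorem. To our knowledge, no such PCP for NP or NEXP was previously known, even with a super-constant number of honest queries.

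**Zero Knowledge against Superposition Queries (Section 5).** The honest prover and verifier are classical. A malicious verifier may be quantum and adaptive, and may hold an arbitrary auxiliary state. Our PCPs have perfect completeness and soundness error $1/2$.

**Theorem 1.** *For every polynomial $q^*$, every language in NP has a PCP with binary proofs of polynomial length that is perfect zero knowledge against $q^*(n)$ superposition queries. The verifier uses $O(\log n)$ random bits and $O(1)$ non-adaptive queries. Given a witness, the prover runs in probabilistic polynomial time.*

**Theorem 2.** *Every language in NEXP has a PCP with binary proofs of length $2^{\mathrm{poly}(n)}$ and $O(1)$ non-adaptive queries that is perfect zero knowledge against $2^n$ superposition queries. Simulating $t\le 2^n$ queries takes time $\mathrm{poly}(n,t)$.*

The same PCPs also have exact classical simulators for classical verifiers. Table 1 compares Theorem 1 with earlier constructions.

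| Construction | Honest queries | Length | Classical queries | Superposition queries |
|---|---|---|---|---|
| [KPT97] | polylogarithmic, adaptive | polynomial | statistical | – |
| [GOS25] | $O(1)$ | polynomial | perfect | – |
| [PF26] | $O(1)$ | quasilinear | perfect (expected time) | – |
| This paper | $O(1)$ | polynomial | perfect | perfect |

*Table 1 (Zero-knowledge PCPs for NP): The last two columns give the quality of efficient simulation. A dash means that we know of no efficient simulator.*

The outcome of $t$ quantum queries depends only on the joint distributions of sets of $2t$ positions [DFNS13, Zha12]. So, perfect classical zero knowledge makes the quantum view independent of which witness was used. This does not give a simulator, and it says nothing when the witness is unique. The following example (proven in Appendix B) applies, for instance, to discrete logarithms.

**Proposition 3.** *Every NP relation with unique witnesses has an exponential-length PCP that is perfect zero knowledge against efficient classical verifiers, but from which an efficient quantum verifier extracts the witness with high probability.*

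**Hiding the Witness (Section 3).** We first replace the statement with a formula whose random satisfying assignments can be simulated. Succinct formulas, implementations, and the scale $\rho$ (which is $\lceil\log_2 n\rceil$ for NP and $n$ for NEXP) are defined in Section 2.

**Theorem 4.** *Let $\Phi$ be a succinct 3-CNF, and let $q=2^{c\rho}$ for a positive integer constant $c$. There is a succinct 4-CNF $\Psi$ that is satisfiable if and only if $\Phi$ is. Each satisfying assignment $w$ of $\Phi$ yields a distribution over satisfying assignments of $\Psi$ that can be implemented for any $t\le q$ queries without access to $w$. In the polynomial regime, this distribution can be sampled in polynomial time given $w$.*

**Simulating the Encoding (Sections 4 and 5).** Next, we encode an assignment as a PCP, in such a way that quantum queries to the PCP reduce efficiently to quantum queries to the assignment.

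**Theorem 5.** *Satisfiability of a succinct 4-CNF has a binary PCP with $O(1)$ non-adaptive queries, whose honest proof can be implemented for $t$ queries using $t^{20}\mathrm{poly}(\rho)$ queries in total to the prover's assignment. In the polynomial regime, the verifier uses $O(\log n)$ random bits and the prover runs in polynomial time. In the exponential regime, the length is $2^{\mathrm{poly}(n)}$.*

### 1.1 Related Work

Zero-knowledge PCPs were introduced by Kilian, Petrank and Tardos [KPT97]. The closest work to ours is that of Gur, O'Connor and Spooner [GOS25], who built on [GOS24] to prove the classical versions of Theorems 1 and 2. We use two of their ideas. One is to share the witness additively and expand each constraint into a sum over the shares, following the commitments of [CFGS22]. The other is that composition preserves zero knowledge because the composed proof is locally computable. Park and Fan [PF26] recently obtained quasilinear length in the classical setting.

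Superposition attacks on zero knowledge were first studied by Damgård, Funder, Nielsen and Salvail [DFNS13]. Their protocol, and those of [CJKMW26], are interactive and rely on a common reference string and computational assumptions.

Our simulators start from Zhandry's compressed oracle method [Zha19], which purifies a random oracle and stores it in the Fourier basis. Classical lazy sampling of random multivariate polynomials is due to [BCFGRS17], using the identity test of Raz and Shpilka [RS05]. Our cutoff polynomials refine a construction of Aaronson and Wigderson [AW09]. An efficient classical sampler for random low-degree extensions was given in [CCGOS23]. Further references appear in Appendix C.

### 1.2 Applications

A proof that is served by a query-limited device remains zero knowledge even if the device fails to measure its inputs. Our guarantee also covers a prover who hands out $q^*$ copies of the state $\sum_i(-1)^{\pi_i}|i\rangle$, where $\pi$ is the proof, since each copy can be made with one query.

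## 2 Model and Overview of our Techniques

All algorithms implicitly receive the instance, which has length $n$. *Efficient* means time $\mathrm{poly}(n,t)$, where $t$ is the query bound. All fields are finite of characteristic 2, so addition and subtraction coincide.

An *oracle* is a function $O:\mathcal X\to\mathbb F$ on a set of bit strings, and a query applies $|x,v\rangle\mapsto|x,v+O(x)\rangle$. A $t$-query algorithm may start in any state and perform arbitrary operations between queries. Any reference system counts as part of its workspace. We only require that its queries be supported on $\mathcal X$, for each oracle under consideration. Proofs are padded with zeros, so this requirement is vacuous for a malicious verifier.

**Definition 6.** Let $\mathcal F$ be a set of oracles, and let $\mathcal D_f$ be a distribution over oracles for each $f\in\mathcal F$. An *implementation of $\mathcal D_f$ from $f$*, for $t$ queries and with *cost* $c$, is an efficiently constructible circuit of Hadamard, NOT and Toffoli gates and at most $c$ queries to $f$. It acts on the query registers and on a private memory, which starts in an efficiently computable basis state. For every $f\in\mathcal F$ we require:

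- **Exactness:** If each query of a $t$-query algorithm is replaced with the circuit, then the final state of the algorithm is exactly the same as with an oracle $O\sim\mathcal D_f$. All resulting queries to $f$ lie in the domain of $f$.
- **Classical queries:** There is also an efficient, stateful, randomized classical procedure that answers $t$ classical queries with the exact distribution, using at most $c$ queries to $f$ per answer.

We will combine implementations in three ways.

1. If $O(x)$ is computed by an efficient deterministic algorithm with $c$ queries to $f$, then computing and uncomputing gives an implementation of cost $2c$.
2. A $t$-query algorithm together with an implementation is a $tc$-query algorithm for $f$. So, any constant number of implementations can be chained.
3. An implementation of $O$ gives one of the concatenation $(f,O)$, with cost $c+1$. Indeed, exactness also holds for algorithms that depend on $f$, and a query to a concatenation is one controlled query to each part. A query is switched off by applying it to a fixed index and a uniform superposition of answers.

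**Definition 7.** A *PCP* consists of a randomized prover, who maps a witness to a proof, and a probabilistic polynomial-time verifier with query access to the proof. Honest proofs are always accepted. On a no-instance, every proof is rejected with probability at least $1/2$. The PCP is *perfect zero knowledge against $q^*$ superposition queries* if, for every $t\le q^*$, the distribution of the honest proof has an implementation from the witness with cost $0$.

**Succinct Formulas.** In the *polynomial regime*, $\rho=\lceil\log_2n\rceil$, and a string is *short* if it has $O(\rho)$ bits. In the *exponential regime*, $\rho=n$, and a string is short if it has $\mathrm{poly}(n)$ bits. A *succinct $k$-CNF* has its variables and clauses indexed by short strings, and the $k$ literals of a given clause are computable in time $\mathrm{poly}(n)$. A literal $(i,b)$ is true when variable $i$ equals $b$.

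By the Cook–Levin theorem and its succinct version (see [BFL91]), every language in NP reduces to satisfiability of a succinct 3-CNF in the polynomial regime. Witnesses map to assignments in polynomial time. Likewise, NEXP reduces to the exponential regime.

### 2.1 Moving Reference Objects

A random function can be simulated against quantum queries by fixing a $2t$-wise independent function in advance [Zha12]. Nothing of this kind can work here. If we could efficiently sample a circuit for a fake proof with the correct local marginals, then running the honest verifier on it would decide the language.

Each random object in our construction is instead a uniform element of a coset of a known subspace. In the Fourier basis, a query updates a short *label* and contributes a phase. The phase is determined by a reference element of the coset, and for a fixed reference it may depend on far too much of the witness. We therefore let the reference depend on the label, and choose it so that each change of phase is cheap to compute. This choice must depend on the label alone, since any extra record of past queries would destroy interference.

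### 2.2 Hiding Assignments

After sharing the witness, each clause says that a long list of bits sums to zero. We write this list on the top row of a cylinder, and re-randomize it row by row until it becomes zero on the bottom row. A reference assignment makes the whole change at a single *seam* between two rows. The simulator keeps moving the seam away from the label.

### 2.3 Random Polynomials

We certify that a polynomial $P$ vanishes on a cube by writing $P=\sum_iZ_iT_i$, where the $Z_i$ are the polynomials defining the cube, as in [BS08]. Our prover chooses the $T_i$ at random. The references are built from a *cutoff* polynomial, which annihilates the label and equals $1$ on almost all of the cube.

The malicious verifier can make far more queries than the degree, so the label does not determine the queried points. We never try to recover them. Instead, each simulator passes a succinctly described linear functional to the next one, with the promise that it is a combination of a few evaluations.

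### 2.4 Basic Tools for Quantum Lazy Sampling

Fix a linear map $\partial:U\to W$ between finite-dimensional $\mathbb F$-spaces, and a functional $\ell_x$ on $W$ for each $x\in\mathcal X$. Suppose that each $f\in\mathcal F$ determines a coset $\mathcal C_f$ of $\partial U$. Let $\mathcal D_f$ be the distribution of the oracle $x\mapsto\ell_x(\sigma)$ for uniform $\sigma\in\mathcal C_f$.

A *history* is a functional $L=\sum_iy_i\ell_{x_i}$ with at most $t$ terms, where $y_i\in\mathbb F$. Its *label* is $\lambda=L\circ\partial$. A *step* is a pair of histories $L$ and $L'=L+y\ell_x$, whose labels we write as $\lambda$ and $\lambda'$.

**Lemma 8.** *Suppose that the following hold, with efficient deterministic algorithms.*

1. *Each label has a unique name of length $\mathrm{poly}(n,t)$, and the name of $0$ is computable. For every step, the name of $\lambda'$ is computable from $x$, $y$ and the name of $\lambda$. The linear dependencies among any $t$ functionals $\ell_x\circ\partial$ are computable.*
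2. *For each $f$ and each label $\lambda$ there is a reference $\sigma_\lambda\in\mathcal C_f$, such that for every step the value*
$$\Theta=L(\sigma_\lambda)+L'(\sigma_{\lambda'})$$
*is computable from $x$, $y$ and the name of $\lambda$, with $c$ queries to $f$.*

*Then $\mathcal D_f$ has an implementation from $f$ for $t$ queries with cost $2tc$.*

*Proof.* Let $\chi(v)=(-1)^{\mathrm{Tr}(v)}$, where $\mathrm{Tr}:\mathbb F\to\mathbb F_2$ is the trace. Let $|\hat y\rangle=|\mathbb F|^{-1/2}\sum_v\chi(yv)|v\rangle$. Changing to this basis takes Hadamard gates and an invertible $\mathbb F_2$-linear map. The memory holds the name of a label, initially $0$.

> **Algorithm 1: Answering one query**
> 1. Change the answer register to the basis $|\hat y\rangle$.
> 2. Compute $\Theta$, multiply the amplitude by $\chi(\Theta)$, and uncompute $\Theta$.
> 3. Compute the name of $\lambda'$. Erase the name of $\lambda$ using $\lambda=\lambda'+y\ell_x\circ\partial$, and swap the two registers.
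> 4. Undo the change of basis.

Fix $\sigma^*\in\mathcal C_f$. The real oracle is given by $\sigma^*+\partial S$ for uniform $S\in U$. We may keep $S$ in uniform superposition in a register that is traced out at the end. This register has the orthonormal basis $|\hat\lambda\rangle=|U|^{-1/2}\sum_S\chi(\lambda(S))|S\rangle$, and starts in $|\hat0\rangle$. A real query acts as
$$|x\rangle|\hat y\rangle|\hat\lambda\rangle\mapsto\chi(y\ell_x(\sigma^*))\,|x\rangle|\hat y\rangle|\widehat{\lambda'}\rangle .$$
So, after $j$ queries the register is supported on labels of histories with at most $j$ terms.

On the span of the labels, define the isometry
$$J|\hat\lambda\rangle=\chi\big(L(\sigma_\lambda+\sigma^*)\big)\,|\text{name of }\lambda\rangle .$$
This does not depend on the choice of the history $L$, because $\sigma_\lambda+\sigma^*\in\partial U$. A real query followed by $J$ produces the name of $\lambda'$ with phase $\chi(L'(\sigma_{\lambda'})+L(\sigma^*))$. Applying $J$ and then Algorithm 1 produces the same state. By induction, the two experiments always differ by the isometry $J$ on the private register, which proves exactness.

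Now consider classical queries $x_1,x_2,\dots$. If $\ell_{x_j}\circ\partial$ is linearly independent of the earlier functionals, then the correct answer is a fresh uniform element. Otherwise, we find a history $L=\ell_{x_j}+\sum_{i<j}y_i\ell_{x_i}$ with label $0$. It is constant on $\mathcal C_f$, and its value determines the answer. We obtain this value by building $L$ one term at a time and adding the resulting values of $\Theta$, which telescope. This takes at most $tc$ queries. ∎

We will always compute $\Theta$ from the identity
$$\Theta=y\,\ell_x(\sigma_{\lambda'})+\lambda(S)\qquad\text{for any }S\in U\text{ with }\partial S=\sigma_\lambda+\sigma_{\lambda'}.\tag{1}$$

## 3 Implementing Random Satisfying Assignments

In this section we work over $\mathbb F_2$. Let $M=100q^4+1$ and $N=M^3$. We identify $c\in\mathbb Z_N$ with its triple of digits $(c_1,c_2,c_3)\in\mathbb Z_M^3$.

### 3.1 The Formula $\Psi$

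For each variable $i$ of $\Phi$, we introduce *shares* $a(i,j)$ for $j\in\mathbb Z_M$. For a clause $z$ with literals $(i_k,b_k)$, define
$$g_z(c)=\prod_{k=1}^3\big(a(i_k,c_k)+b_k\big).$$
Put $w_i=\sum_ja(i,j)$. Since $M$ is odd, $\sum_cg_z(c)=\prod_k(w_{i_k}+b_k)$. This is zero exactly when $w$ satisfies clause $z$.

Each clause $z$ also gets its own *cylinder*, the grid graph on $\mathbb Z_N\times\{0,\dots,M\}$, with one variable per edge. The edge $\mathrm{hor}(c,j)$ joins $(c-1,j)$ to $(c,j)$. For $j\ge1$, the edge $\mathrm{ver}(c,j)$ joins $(c,j-1)$ to $(c,j)$. The constraints are
$$\mathrm{hor}(c,0)=g_z(c),\qquad \mathrm{hor}(c,M)=0,$$
$$\mathrm{hor}(c,j)+\mathrm{hor}(c,j-1)=\mathrm{ver}(c,j)+\mathrm{ver}(c-1,j)\qquad(1\le j\le M).$$
Each constraint involves at most four variables, so together they form a succinct 4-CNF $\Psi$. The last constraint makes $\sum_c\mathrm{hor}(c,j)$ independent of $j$. Hence, any solution of $\Psi$ has $\sum_cg_z(c)=0$ for all $z$, and yields a solution of $\Phi$.

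Conversely, given a solution $w$ of $\Phi$, choose the shares uniformly subject to $\sum_ja(i,j)=w_i$. Let $\Gamma_z(c)=g_z(0)+\dots+g_z(c)$. Since $g_z$ sums to zero, $\Gamma_z(c)+\Gamma_z(c-1)=g_z(c)$ for every $c\in\mathbb Z_N$.

Give the vertex $(c,0)$ the *potential* $\Gamma_z(c)$, and give $(c,M)$ the potential $0$. The remaining *interior* vertices get independent uniform potentials. Assign to each edge the sum of the potentials of its endpoints. This assignment satisfies $\Psi$, and in the polynomial regime it is sampled in polynomial time.

### 3.2 Moving the Seam

**Lemma 9.** *Let $t\le q$, and let $g$ range over all families $(g_z)$ with $\sum_cg_z(c)=0$ for every $z$. The random edge assignment has an implementation from $g$ for $t$ queries with cost $8t^3$.*

*Proof.* We apply Lemma 8, where $U$ is the space of interior potentials and $\partial$ maps potentials to edge values. A history $L$ is a set of at most $t$ edges. Its label is the set of interior vertices of odd degree in $L$, and we name it by a sorted list. Condition 1 is immediate.

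Given $\lambda$, let $r$ be the least integer greater than $t$ such that no vertex of $\lambda$, in any cylinder, lies in rows $r-t,\dots,r+t$. Each of the at most $2t$ vertices excludes $2t+1$ values, so $r+t\le 9t^2<M$.

The reference $\sigma_\lambda$ uses the potential $\Gamma_z$ on rows $j\le r$, and $0$ on rows $j>r$. Under this reference, each horizontal edge has value $g_z(c)$ or $0$. The *seam* edge $\mathrm{ver}(c,r+1)$ has value $\Gamma_z(c)$, and all other vertical edges have value $0$.

We claim that $L(\sigma_\lambda)$ is a sum of at most $2t^2$ values of $g$, at positions that do not depend on $g$. Consider a connected component of $L$ that contains a seam edge. All its vertices lie in rows $r-t,\dots,r+t$, so they are interior and have even degree. Thus, the component crosses the seam an even number of times, and we can pair up its seam edges.

The columns $c,c'$ of a pair have cyclic distance at most $t$. So, $\Gamma_z(c)+\Gamma_z(c')$ is the sum of $g_z$ over an arc of length at most $t$. There are at most $t/2$ pairs and at most $t$ horizontal edges, which proves the claim. Consequently, $\Theta$ is a sum of at most $4t^2$ values of $g$.

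It remains to find these values from the label. In (1), we can take $S$ to be $\Gamma_z$ on the rows between the seams of $\lambda$ and $\lambda'$, and zero elsewhere. This writes $\Theta$ as an explicit sum of at most $2t+2$ prefix sums. Therefore
$$\Theta=\sum_z\sum_{c\in E_z}g_z(c),$$
where the sets $E_z$ consist of $O(t)$ computable intervals in total.

Two subsets of $\mathbb Z_N$ define the same linear form on zero-sum vectors only if they are equal or complementary. We replace each $E_z$ with its complement whenever that is smaller. By the claim, at most $4t^2$ positions remain, and we query them. ∎

### 3.3 Removing the Shares

Each value of $g$ is computed from three shares. So, $t\le q$ queries to the whole assignment reduce to $t'=t(48t^3+1)<M/2$ queries to the shares.

We apply Lemma 8 once more, with $\partial$ the inclusion of the space of sharings of zero. A history is a set of at most $t'$ positions. Two histories have the same label only if their symmetric difference is a union of complete sets $\{i\}\times\mathbb Z_M$, which forces them to be equal. Thus, a history can serve as the name of its label, and any $t'$ distinct positions are linearly independent.

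As the reference, take any sharing of $w$ that vanishes on the history. Then $\Theta=0$, and the cost is $0$. This completes the proof of **Theorem 4**.

## 4 Implementing Random Polynomials

Let $H\subseteq\mathbb F$ have size $h\ge2$. Let $\mathcal P_d$ be the space of polynomials in $X_1,\dots,X_m$ of *individual* degree at most $d$, and let $\mathcal I_d\subseteq\mathcal P_d$ consist of those that vanish on $H^m$. Throughout, $m$, $|\mathbb F|$ and all degrees are at most $\mathrm{poly}(n)$, and the sparsity parameter $s\ge1$ is at most $\mathrm{poly}(n,t)$.

For $a\in H^i$, let $\delta_a(X_1,\dots,X_i)$ be the Lagrange polynomial of individual degree less than $h$ that indicates $a$ on $H^i$. Put $Z_i=\prod_{\alpha\in H}(X_i+\alpha)$. Let $Q_i$ and $R_i$ be the quotient and remainder operators for division by $Z_i$, and define
$$K_i=Q_iR_1\cdots R_{i-1}.$$
These operators do not increase individual degrees. Since $Z_iQ_i=\mathrm{Id}+R_i$, telescoping gives
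$$\sum_{j<i}Z_jK_jg=g+R_1\cdots R_{i-1}g\qquad(1\le i\le m+1).\tag{2}$$
In particular, $g=\sum_iZ_iK_ig$ whenever $g$ vanishes on $H^m$.

### 4.1 Data Structure

A functional $\nu$ on $\mathcal P_d$ is *supported on* $Y\subseteq\mathbb F^m$ if it is a linear combination of evaluations at points of $Y$. It is *$s$-sparse* if this holds for some $Y$ with $|Y|\le s$. We identify $\nu$ with its table of values on monomials, which is a function on $\{0,\dots,d\}^m$.

A *train* for a function $\nu:\Sigma^m\to\mathbb F$ is a list of matrices $N_i(\alpha)$, for $\alpha\in\Sigma$, such that
$$\nu(\alpha_1,\dots,\alpha_m)=N_1(\alpha_1)\cdots N_m(\alpha_m).$$
Its *width* is the largest matrix dimension. Trains are also known as tensor trains, or read-once oblivious algebraic branching programs. The *rows* of $\nu$ at cut $i$ are the functions $\nu(\alpha,\cdot)$ for $\alpha\in\Sigma^i$.

The next lemma collects standard facts [Nis91, RS05]. A proof is included in Appendix A.

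**Lemma 10.** *The following tasks take deterministic polynomial time.*

- *(a) Given trains for $\nu_1,\dots,\nu_k$, find at most $k$ strings such that any linear combination of the $\nu_j$ that vanishes on them is identically zero. In particular, find all linear dependencies among the $\nu_j$.*
- *(b) Given a train for $\nu$, find for each cut a set of prefixes whose rows form a basis of the row space. Also find a canonical train, depending only on $\nu$, whose width is the largest size of these bases (or $1$ if $\nu=0$).*
- *(c) Given a train for $\nu$, list its non-zero entries, in polynomial time per entry.*

The rows of an $s$-sparse functional span a space of dimension at most $s$. So, its canonical train has width at most $s$. For a polynomial $A\in\mathcal P_d$, let $A^{[s]}$ be the oracle that maps the canonical train of an $s$-sparse functional $\nu$ to $\nu(A)$. We never need to test membership in this domain. Evaluating $A$ at a point is a special case of such a query.

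Call a linear map *explicit* if it is given as a sum of polynomially many tensor products of maps that each act on one variable. Examples are $K_i$, the map $g\mapsto g(b)\delta_b$, interpolation from $H^m$, and multiplication by a sum of polynomially many products of univariate polynomials. Polynomial-size sums and constant-length compositions of explicit maps are explicit.

Given a train for $\nu$ and an explicit map $E$, we can compute a train for $\nu\circ E$. A tensor product replaces the matrices at each position with linear combinations of them, and a sum is handled with block-diagonal matrices.

### 4.2 Cutoff Polynomials

An *$s$-cutoff* is a pair $(u,B)$, where $B\subseteq H^m$ has size at most $s$, and $u\in\mathcal P_{2h}$ equals $0$ on $B$ and $1$ on $H^m\setminus B$.

**Lemma 11.**

- *(a) For every $Y\subseteq\mathbb F^m$ with $|Y|\le s$, there is an $s$-cutoff such that $u$ vanishes on $Y$.*
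- *(b) Let $\lambda=(\lambda_k)$ be a tuple of functionals on $\mathcal P_{c+2h}$, supported on a common set $Y$ of at most $s$ points. Given only their trains, we can efficiently compute an $s$-cutoff such that $\lambda_k(ug)=0$ for all $k$ and all $g\in\mathcal P_c$. The cutoff depends only on $\lambda$, and multiplication by $u$ is explicit.*

*Proof.* We define a linear map $\Lambda$ on $\mathcal P_h$. In part (a), $\Lambda(p)$ is the restriction of $p$ to $Y$. In part (b), $\Lambda(p)$ is the tuple of functionals $g\mapsto\lambda_k(pg)$ on $\mathcal P_{c+h}$. In both cases $\Lambda(p)$ depends only on $p|_Y$, so $\Lambda$ has rank at most $s$.

Let $B_0$ contain only the empty string. For $i=1,\dots,m$, scan the strings $a\in B_{i-1}\times H$ in lexicographic order. Place $a$ in $B_i$ if $\Lambda(\delta_a)$ is linearly independent of the vectors already chosen at this level. Thus $|B_i|\le s$.

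Call each remaining string a *leaf*. A leaf $a$ of length $i$ has unique coefficients $\gamma_{ab}$ such that
$$v_a=\delta_a+\sum_{b\in B_i}\gamma_{ab}\delta_b\in\ker\Lambda .$$
Set $B=B_m$ and $u=\sum_{\text{leaves }a}\delta_av_a$.

On $H^m$ we have $\delta_av_a=\delta_a$, because distinct strings of the same length indicate disjoint subcubes. The subcubes of the leaves partition $H^m\setminus B$, so $(u,B)$ is an $s$-cutoff. In part (a), each $v_a$ vanishes on $Y$. In part (b), $\lambda_k(v_a\cdot\delta_ag)=0$, because $\delta_ag\in\mathcal P_{c+h}$.

There are at most $msh$ leaves, and each contributes at most $s+1$ products of univariate polynomials. In part (b), Lemma 10(a) supplies the independence tests and the coefficients. Every choice is determined by $\Lambda$, and hence by $\lambda$. ∎

### 4.3 Random Low-Degree Extensions

For $f:H^m\to\mathbb F$, let $\hat f=\sum_bf(b)\delta_b$. The *random extension* of $f$ is
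$$A=\hat f+\sum_iZ_iS_i\in\mathcal P_{6h},$$
where the $S_i\in\mathcal P_{5h}$ are uniform and independent.

**Lemma 12.** *The oracle $A^{[s]}$ has an implementation from $f$ for $t$ queries with cost $8t^2s$.*

*Proof.* We apply Lemma 8 with $U=\mathcal P_{5h}^m$ and $\partial S=\sum_iZ_iS_i$. A history $L$ is supported on a set $Y$ of at most $ts$ points. So are all the components $\lambda_i=L(Z_i\,\cdot)$ of its label. We name the label by the canonical trains of these components, and Lemma 10 gives Condition 1.

For any cutoff, put
$$\sigma^{u,B}=u\hat f+\sum_{b\in B}f(b)\delta_b\in\mathcal P_{3h}.$$
This agrees with $f$ on $H^m$. By (2), $\sigma^{u,B}+\hat f=\partial S$ for some $S\in\mathcal P_{3h}^m$. We take $\sigma_\lambda=\sigma^{u,B}$, where $(u,B)$ is obtained from $\lambda$ by Lemma 11(b) with $c=3h$.

For the analysis only, let $(\tilde u,\tilde B)$ be a $ts$-cutoff that vanishes on $Y$. Write $\hat f+\sigma^{\tilde u,\tilde B}=\partial S$ with $S\in\mathcal P_{3h}^m$. Then $L(u\,\partial S)=\sum_i\lambda_i(uS_i)=0$. Also $L(u\tilde u\hat f)=0$, since $\tilde u$ vanishes on $Y$. Therefore
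$$L(\sigma_\lambda)=\sum_{b\in\tilde B}f(b)L(u\delta_b)+\sum_{b\in B}f(b)L(\delta_b).$$
This holds for every $f$. So, $\Theta$ is a linear form in $f$ with at most $4ts$ non-zero coefficients.

On the other hand, (1) and (2) give
$$\Theta=y\,\ell_x(\sigma_{\lambda'})+\sum_i\lambda_i\big(K_i(\sigma_\lambda+\sigma_{\lambda'})\big).$$
The maps $f\mapsto\sigma_\lambda$ and $f\mapsto\sigma_{\lambda'}$ are explicit. Hence, we can compute a train over the alphabet $H$ for the coefficients of $\Theta$. We list the non-zero coefficients by Lemma 10(c), and query $f$ at those points. ∎

### 4.4 Random Vanishing Certificates

For a family of polynomials $S=(S_{ij})_{i<j}$, put $S_{ji}=S_{ij}$. In this subsection, $\partial S$ denotes the $m$-tuple with entries $(\partial S)_i=\sum_{j\ne i}Z_jS_{ij}$. In characteristic 2, we have $\sum_iZ_i(\partial S)_i=0$. We need the following explicit converse, which is an instance of the exactness of the Koszul complex.

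**Lemma 13.** *If $\sum_jZ_j\tau_j=0$, then $\tau=\partial S$, where $S_{ij}=K_i\tau_j$ for $i<j$.*

*Proof.* Apply $K_i$ to the hypothesis. The terms with $j<i$ vanish, and the term with $j=i$ becomes $R_1\cdots R_{i-1}\tau_i$. Thus $\sum_{j>i}Z_jK_i\tau_j=R_1\cdots R_{i-1}\tau_i$. Adding (2) with $g=\tau_i$ gives $(\partial S)_i=\tau_i$. ∎

Fix $d$, let $e=d+3h$, and assume that $|\mathbb F|>e$. Write $KP=(K_1P,\dots,K_mP)$. The *random certificate* of $P\in\mathcal I_d$ is
$$T=KP+\partial S\in\mathcal P_{e+5h}^m,$$
where the $S_{ij}\in\mathcal P_{e+4h}$ are uniform and independent. It always satisfies $\sum_iZ_iT_i=P$.

**Lemma 14.** *Let $s=8t^2(e+2)$. The oracle $(i,x)\mapsto T_i(x)$ has an implementation from $P^{[s]}$ for $t$ queries with cost $2t$.*

*Proof.* We apply Lemma 8. A history is a tuple $L=(L_1,\dots,L_m)$, made of at most $t$ evaluations in total. Let $Y$ be the set of their points. The label consists of the functionals
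$$\lambda_{ij}=L_i(Z_j\,\cdot)+L_j(Z_i\,\cdot)\quad\text{on }\mathcal P_{e+4h}.$$
All of them are supported on $Y$. Canonical trains again give Condition 1.

**Choosing the reference.** For a $t$-cutoff $(u,B)$ and any $P\in\mathcal P_e$, define
$$E^{u,B}(P)_i=P\cdot K_i\Big(1+u+\sum_{b\in B}\delta_b\Big)+\sum_{b\in B}K_i(\delta_bP),$$
$$\sigma^{u,B}(P)=u\cdot KP+E^{u,B}(P).$$
Both tuples lie in $\mathcal P_{e+2h}^m$. The polynomial $1+u+\sum_b\delta_b$ vanishes on $H^m$. So, for $P\in\mathcal I_e$, equation (2) gives
$$\sum_iZ_i\,\sigma^{u,B}(P)_i=uP+\Big(1+u+\sum_b\delta_b\Big)P+\sum_b\delta_bP=P.$$
By Lemma 13, for every $P\in\mathcal I_e$,
$$\sigma^{u,B}(P)+KP=\partial S\quad\text{with all }S_{ij}\in\mathcal P_{e+2h}.\tag{3}$$
We take $\sigma_\lambda(P)=\sigma^{u,B}(P)$, where $(u,B)$ is obtained from $\lambda$ by Lemma 11(b) with $c=e+2h$. By (3), it lies in the correct coset.

**The phase depends on few values of $P$.** Observe that
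$$R_1\cdots R_{i-1}(\delta_bP)=\delta_b\cdot P(b_1,\dots,b_{i-1},X_i,\dots,X_m).$$
Hence, the value of $K_i(\delta_bP)$ at $x$ is a linear function of the univariate polynomial $P(b_{<i},\cdot,x_{>i})$. By interpolation, it is a combination of $e+1$ values of $P$. So, for any $t$-cutoff, each value $E^{u,B}(P)_i(x)$ is a combination of at most $t(e+2)$ values of $P$.

Let $(\tilde u,\tilde B)$ be a $t$-cutoff that vanishes on $Y$, and let $P\in\mathcal I_e$. Apply (3) to $(\tilde u,\tilde B)$ and multiply by $u$. We have $L(u\,\partial S)=\sum_{i<j}\lambda_{ij}(uS_{ij})=0$ and $L(u\tilde u\,KP)=0$. It follows that $L(u\,KP)=L(u\,E^{\tilde u,\tilde B}(P))$, and therefore
$$L(\sigma_\lambda(P))=L\big(u\,E^{\tilde u,\tilde B}(P)\big)+L\big(E^{u,B}(P)\big).$$
The right side is a $2t^2(e+2)$-sparse functional of $P$. The same holds for $L'$. Thus, on $\mathcal I_e$, the value $\Theta$ agrees with some $(s/2)$-sparse functional $\nu_0$.

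**Computing the phase.** Define a functional on $\mathcal P_e$ by
$$\nu(P)=y\,\ell\big(\sigma_{\lambda'}(P)\big)+\sum_{i<j}\lambda_{ij}\Big(K_i\big(\sigma_\lambda(P)_j+\sigma_{\lambda'}(P)_j\big)\Big),$$
where $\ell$ is the evaluation being queried. All the maps involved are explicit, so we can compute a train for $\nu$. By (1) and Lemma 13, $\nu=\Theta=\nu_0$ on $\mathcal I_e$.

**Making the query sparse.** We cannot query $\nu$ directly, because it need not be sparse on the whole polynomial space. However, the functionals $\nu(Z_i\,\cdot)$ on $\mathcal P_{d+2h}$ equal $\nu_0(Z_i\,\cdot)$. So, they have a common support of size at most $s/2$. Apply Lemma 11(b) to them with $c=d$, and let $(u^*,B^*)$ be the resulting $(s/2)$-cutoff. For $P\in\mathcal P_d$, define
$$\nu^*(P)=\nu\Big((1+u^*)P+\sum_{b\in B^*}P(b)\delta_b\Big).$$
The argument always lies in $\mathcal I_e$, so we may replace $\nu$ with $\nu_0$ here. This shows that $\nu^*$ is supported on the union of $B^*$ and the support of $\nu_0$. Hence, $\nu^*$ is $s$-sparse.

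If $P\in\mathcal I_d$, then each $P(b)$ is zero, and $\nu(u^*P)=\sum_i\nu(Z_iu^*K_iP)=0$. Thus $\nu^*(P)=\nu(P)=\Theta$. We compute the canonical train of $\nu^*$ and obtain $\Theta$ with one query to $P^{[s]}$. ∎

### 4.5 Products of Extensions

Split the variables into blocks $X^0,X^1,\dots,X^4$ and single variables $V_1,\dots,V_4$. Let $A$ have individual degree at most $6h$. Let $\varphi$ be given by an arithmetic formula of size $\mathrm{poly}(n)$ and formal degree at most $\Delta$. With $d=\Delta+6h$, define
$$P=\varphi\cdot\prod_{k=1}^4\big(A(X^k)+V_k\big)\in\mathcal P_d.\tag{4}$$

**Lemma 15.** *A query to $P^{[s]}$ can be answered by an efficient deterministic algorithm with $4s^2$ queries to $A^{[s]}$.*

*Proof.* Let the query $\nu$ be supported on $Y$, where $|Y|\le s$.

We first compute a train for $\mu=\nu(\varphi\,\cdot)$ on $\mathcal P_{6h}$, by recursion on the formula. Multiplication by a variable or a constant is explicit. At a sum gate, we multiply by each child and add the results. At a product gate, we multiply by one child and then by the other. Multiplying by a subformula lowers the degree bound of the domain by its formal degree. Every intermediate functional is supported on $Y$, so its canonical train has width at most $s$. Each gate is visited once, so the recursion is efficient.

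A *slice* for block $k$ is a functional $g\mapsto\mu(\alpha\,g(X^k)\,\beta)$, where $\alpha$ and $\beta$ are monomials in the variables before and after that block. Every slice is supported on a projection of $Y$, so it is $s$-sparse.

Apply Lemma 10(b) to $\mu$ at the cut before the block, and to the reversal of $\mu$ at the cut after it. This gives at most $s$ prefixes and at most $s$ suffixes. Expanding first the prefix and then the suffix shows that the corresponding slices, of which there are at most $s^2$, span all slices. We query each of them on $A$.

By Lemma 10(a), we can find at most $s^2$ monomials on which no non-zero combination of these slices vanishes. So, we can solve a linear system for a polynomial $A_k$, supported on these monomials, that agrees with $A$ under every slice.

Replacing $A(X^k)$ with $A_k(X^k)$ does not change $\mu\big(\prod_k(A(X^k)+V_k)\big)$, as one sees by expanding the other factors into monomials. After all four replacements, the product has at most $(s^2+1)^4$ monomials, and we evaluate $\mu$ on it directly. ∎

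## 5 The Constant-Query PCP

We use two standard results.

**Lemma 16 (Low-degree test [ALMSS98, FS95]).** *There are absolute constants $\epsilon_0,C>0$ with the following property. Let $|\mathbb F|\ge CD^3$, $\epsilon\le\epsilon_0$, and $G':\mathbb F^k\to\mathbb F$. Suppose that, for uniform $x,v\in\mathbb F^k$, the function $\theta\mapsto G'(x+\theta v)$ has expected relative distance at most $\epsilon$ from the univariate polynomials of degree at most $D$. Then $G'$ is within relative distance $2\epsilon$ of a polynomial of total degree at most $D$.*

**Lemma 17 (PCPs of proximity [Din07]; see also [BGHSV06]).** *For each constant $\epsilon>0$, there are a deterministic prover and a non-adaptive verifier, both running in polynomial time, with the following property. Given a Boolean circuit $\mathsf C$, the verifier uses $O(\log|\mathsf C|)$ random bits and reads $O(1)$ bits from an input and a binary proof. A satisfying input, together with the proof that the prover computes from it, is always accepted. An input at relative distance more than $\epsilon$ from every satisfying input is rejected with probability at least $1/2$, for every proof.*

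Fix $\epsilon=\min(\epsilon_0/9,1/100)$ and a succinct 4-CNF $\Psi$.

### 5.1 Arithmetization

Let $h=\max(2,\rho)$ in the polynomial regime, and $h=2$ in the exponential regime. We take $0,1\in H$. Encode the variables of $\Psi$ as points of $H^{m_0}$. In (4), the blocks $X^1,\dots,X^4$ have $m_0$ variables each, and $m$ denotes the total number of variables.

We choose $\varphi$ with the following property on $H^m$. The tuple $((X^k,V_k))_{k\le4}$ is a clause of $\Psi$ if and only if $\varphi\ne0$ for some value of $X^0$.

- In the polynomial regime, $X^0$ is empty, and $\varphi$ is the sum of the Lagrange polynomials of the distinct clauses. Here $m=O(\rho/\log h)$ and $\Delta=mh$.
- In the exponential regime, consider a circuit that computes a clause from its index and compares it with $((X^k,V_k))_{k\le4}$. The block $X^0$ lists the index and the gate values. The formula $\varphi$ is the product of the output bit and of constant-size indicators that each gate is correct. Here $m,\Delta\le\mathrm{poly}(n)$.

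If $A$ extends a satisfying assignment, then $P$ vanishes on $H^m$. Conversely, suppose that $P$ vanishes on $H^m$ for some function $A$. Then every clause has a literal $(i,b)$ with $A(i)=b$. Replacing the non-Boolean values of $A$ with $0$ gives a satisfying assignment.

Put $D=m(d+8h+1)$. Let $|\mathbb F|$ be the least power of two that is at least $C'D^3$, for a sufficiently large constant $C'$. In both regimes, $|\mathbb F|=\mathrm{poly}(\rho)$.

Let $f$ be the prover's satisfying assignment, extended by zeros to $H^{m_0}$. The prover samples a random extension $A$ of $f$, and then a random certificate $T$ of $P$.

Fix distinct elements $\theta_0,\dots,\theta_{m+4}\in\mathbb F$. Interpolating in one new variable gives a polynomial $G$ on $\mathbb F^{m+1}$, of total degree at most $D$, with
$$G(\theta_0,X)=A(X_1,\dots,X_{m_0}),\qquad G(\theta_i,X)=T_i(X)\quad(1\le i\le m).$$
For every $\xi=(\xi^0,\dots,\xi^4,v_1,\dots,v_4)\in\mathbb F^m$, it satisfies
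$$\varphi(\xi)\prod_{k=1}^4\big(G(\theta_0,\xi^k,0,\dots,0)+v_k\big)=\sum_{i=1}^mZ_i(\xi)\,G(\theta_i,\xi).\tag{5}$$
This equation reads $G$ at $\kappa=m+4$ points, which we call $p_1,\dots,p_\kappa$.

### 5.2 The Verifier

We now use the standard line-and-curve construction [ALMSS98], followed by composition [BGHSV06]. The first part of the proof is the table of $G$. Each value $v$ is written in the Hadamard code $(\mathrm{Tr}(\beta v))_{\beta\in\mathbb F}$, which has relative distance $1/2$.

A *seed* consists of a uniform line $\theta\mapsto x+\theta v$ in $\mathbb F^{m+1}$, a uniform $\xi\in\mathbb F^m$, and a uniform $p_0\in\mathbb F^{m+1}$. Let $\gamma$ be the curve of degree at most $\kappa$ with $\gamma(\theta_j)=p_j$ for $0\le j\le\kappa$. The *view* of the seed consists of the $2|\mathbb F|$ blocks of the table along the line and the curve. A circuit checks that:

- every block is a codeword;
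- the values along the line form a polynomial of degree at most $D$;
- the values along the curve form a polynomial of degree at most $\kappa D$, whose values at $\theta_1,\dots,\theta_\kappa$ satisfy (5).

We hard-wire $\xi$, $\varphi(\xi)$ and the $Z_i(\xi)$, so the circuit has size $\mathrm{poly}(|\mathbb F|)$. The second part of the proof contains the proof from Lemma 17 for each seed. The verifier picks a seed and runs the verifier of Lemma 17 on its view.

Completeness is immediate. The length is $|\mathbb F|^{O(m)}$, and the verifier uses $O(m\log|\mathbb F|)$ random bits. In the polynomial regime these are $\mathrm{poly}(n)$ and $O(\log n)$, and the prover runs in polynomial time.

**Lemma 18.** *If $\Psi$ is unsatisfiable, then every proof is rejected with probability at least $\epsilon/2$.*

*Proof.* Call a seed *good* if its view is within distance $\epsilon$ of a satisfying input. By Lemma 17, it suffices to show that $\Psi$ is satisfiable whenever a seed is good with probability at least $1-\epsilon$.

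Decode each block to a nearest codeword, obtaining a function $G'$. A block that is not decoded to a given codeword has distance at least $1/4$ from it. So, for a good seed, $G'$ disagrees with the nearby satisfying input on at most an $8\epsilon$ fraction of the line, and on at most an $8\epsilon$ fraction of the curve. The expected distance in Lemma 16 is therefore at most $9\epsilon$. Hence, $G'$ is $18\epsilon$-close to a polynomial $G$ of total degree at most $D$.

For $\theta\notin\{\theta_1,\dots,\theta_\kappa\}$, the point $\gamma(\theta)$ is uniform. Thus, $G$ and $G'$ disagree on an expected fraction at most $18\epsilon+\kappa/|\mathbb F|\le19\epsilon$ of the curve. By Markov's inequality, with probability at least $1-39\epsilon>1/2$, the seed is good and this fraction is at most $1/2$.

For such a seed, $G\circ\gamma$ agrees with the curve polynomial of the satisfying input on a fraction at least $1/2-8\epsilon>\kappa D/|\mathbb F|$ of the field. The two polynomials are therefore equal, and $G$ satisfies (5) at $\xi$.

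So, (5) holds for more than half of all $\xi$. Both sides have total degree at most $6D<|\mathbb F|/2$, so it holds identically by the Schwartz–Zippel lemma. The right side vanishes on $H^m$, which implies that $\Psi$ is satisfiable. ∎

A constant number of independent repetitions reduces the soundness error to $1/2$.

### 5.3 Putting It All Together

*Proof of Theorem 5.* It remains to implement the honest proof from $f$. We chain the following reductions, starting from $t$ queries.

1. Each bit of the proof is efficiently computable from at most $2|\mathbb F|$ values of $G$. Each value of $G$ is computable from $m+1$ values of $(A,T)$. This gives $t_1=O(m|\mathbb F|t)$ queries to $(A,T)$.
2. Put $s=8t_1^2(e+2)$. For each fixed $A$, Lemmas 14 and 15 implement $(A,T)$ from $A^{[s]}$. This takes $t_2=O(t_1^2s^2)$ queries in total.
3. Lemma 12 implements $A^{[s]}$ from $f$, with $O(t_2^3s)$ queries in total.

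The final count is $O(t_1^{20}e^7)=t^{20}\mathrm{poly}(\rho)$, and every reduction is efficient. ∎

*Proof of Theorems 1 and 2.* Reduce the language to a succinct 3-CNF $\Phi$ in the appropriate regime. Choose an integer constant $c$ such that $q^*\le2^{c\rho}$ for all large $n$. For Theorem 2, take $q^*=2^n$ and $c=1$. Apply Theorem 4 with $q=2^{(20c+1)\rho}$ to obtain $\Psi$. The prover samples a random satisfying assignment of $\Psi$, and encodes it by Theorem 5. Completeness, soundness and the resource bounds follow from those two theorems.

By Theorem 5, any $t\le q^*$ queries to the proof reduce to $t^{20}\mathrm{poly}(\rho)$ queries to the assignment. For all large $n$, this is at most $t^{20}2^\rho\le q$. So, Theorem 4 answers these queries exactly, in time $\mathrm{poly}(n,t)$, without the witness. For the finitely many remaining input lengths, the verifier decides the language from a table and the proof is empty. ∎

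## 6 Open Problems

We made no attempt to optimize the polynomial overhead, and several questions remain.

**Parameters**
- Can the length be quasilinear in the verification time and in $q^*$, as it is for classical queries [PF26]?
- Can $t$ queries to the PCP of Theorem 5 be implemented with $t\cdot\mathrm{poly}(\rho)$ queries to the assignment?

**Other Constructions**
- Is the PCP of [GOS25] itself zero knowledge against superposition queries?
- Is there a separation like Proposition 3 for proofs of polynomial length?

## A Omitted Proofs from Section 4: Computing with Trains

*Proof of Lemma 10.* (a) Combine the trains with block-diagonal matrices, stacking the column vectors at the last position. The product $N_1(\alpha_1)\cdots N_m(\alpha_m)$ is then the column $(\nu_1(\alpha),\dots,\nu_k(\alpha))$.

For $i=m,\dots,1$, we maintain a set $J_i$ of suffixes whose vectors $N_i(\alpha_i)\cdots N_m(\alpha_m)$ form a basis of the span of all such vectors. We start with $J_{m+1}$ containing only the empty string. The suffixes in $\Sigma\times J_{i+1}$ give a spanning set, so Gaussian elimination finds $J_i$. The set $J_1$ has at most $k$ strings and has the required property.

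(b) The zero function receives a fixed train. Otherwise, let $I_0$ contain only the empty string. If the rows of $I_{i-1}$ span the row space at cut $i-1$, then the rows of $I_{i-1}\times\Sigma$ span the row space at cut $i$. Each row has a train, so part (a) lets us select the lexicographically first basis $I_i$ among them.

Let $N_i(\alpha)$ be the matrix that expresses the rows of $I_{i-1}\times\{\alpha\}$ in this basis. The set $I_m$ contains a single string, and we multiply the last matrices by the value of $\nu$ on it. The resulting train computes $\nu$, and every choice depends only on $\nu$.

(c) Search the tree of prefixes, using part (a) to discard each prefix whose row is zero. Every surviving prefix extends to a non-zero entry. ∎

## B Classical Zero Knowledge Does Not Suffice

*Proof of Proposition 3.* By prepending a bit, we may assume that the witness $w$ is a non-zero string of length $k=\mathrm{poly}(n)$. By [GOS25, Theorem 1], every language in NEXP has an exponential-length PCP that is perfect zero knowledge against all efficient classical verifiers. Append to such a proof the table of a function $F:\{0,1\}^k\to\{0,1\}^{3k}$, chosen uniformly subject to $F(v)=F(v\oplus w)$. The honest verifier ignores this table.

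A classical simulator handles a query to $F(v)$ as follows. For each earlier query $v'$, it checks whether $v=v'$ or $v\oplus v'$ is a valid witness. If so, it reuses the value $F(v')$. Otherwise, it samples a fresh value. Since the witness is unique, this simulation is exact.

With probability at least $1-2^{-k}$, the function $F$ has no further collisions. In that case, Simon's algorithm [Sim97] recovers $w$ with high probability, using $O(k^2)$ superposition queries to bits of the proof. ∎

## C Additional Related Work

**Quantum parties in zero knowledge.** Watrous [Wat09] proved that several interactive proofs are zero knowledge against quantum verifiers. The multi-prover results of [CFGS22, GSY19] address entangled provers, while the verifier's questions are classical.

**Compressed oracles.** Foxman, Lombardi, Ma, Nehoran and Wright [FLMNW26] give exact recording oracles for Haar-random elements of any closed subgroup of the unitary group. Efficient updates depend on the group. In our setting the group is abelian, and the difficulty is that the oracle is drawn from a coset that the simulator does not know.
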